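\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lemme}{Lemma}
\newtheorem{theoreme}[lemme]{Theorem}
\newtheorem{prop}[lemme]{Proposition}
\newtheorem{coro}[lemme]{Corollary}
\newtheorem*{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemme]{Definition}
\theoremstyle{remark}
\newtheorem*{ques}{Question}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Tab}{\mathcal{K}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Periodic orbits of a generic convex billiard: the closing lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Can a billiard trajectory be made periodic by a small deformation of the table? We prove that it can, for convex tables of positive curvature in any dimension and for deformations that are small in the $C^2$ topology. This is the billiard counterpart of the closing lemma of Pugh and Robinson.

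We also prove that the periodic orbits of a $C^2$-generic convex table are dense in the phase space, and that they equidistribute towards the Liouville measure. The proof uses random deformations carried by finer and finer grids of the boundary. For such deformations, the cycles of a discretization of the phase space can be turned into true periodic orbits.
\end{abstract}

\maketitle

\section{Introduction}

A ray of light trapped in a convex mirror comes back, for almost every initial condition, arbitrarily close to its initial position and direction. One would like to bend the mirror slightly so that the ray closes up. But the return takes a long time, and meanwhile the ray hits the part to be bent many times, from unrelated directions. Each of these impacts is disturbed, and the return is lost.

Changing the mirror near one point thus changes the billiard map near a whole submanifold of the phase space. The billiard map involves the normal to the boundary, so the $C^1$ topology on maps corresponds to the $C^2$ topology on tables. The closing problem for billiards reads as follows.

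\begin{ques}
Can any trajectory of a convex billiard be made periodic by a $C^2$-small deformation of the table? Are the periodic orbits of a $C^2$-generic table dense in the phase space?
\end{ques}

When arbitrary perturbations of the map are allowed, the answer is classical. C.~Pugh \cite{Pu} proved the $C^1$ closing lemma, C.~Pugh and C.~Robinson \cite{PR} its conservative version, and R.~Ma\~n\'e \cite{Ma} its ergodic version. For area-preserving maps of surfaces, density and equidistribution are now known in the $C^\infty$ topology \cite{AI,CPZ,EH,Pr}. All these proofs leave the class of billiards. Geodesic flows raise a similar difficulty (see \cite{CM}). There, L.~Rifford \cite{Ri} closed orbits by $C^1$-small changes of the metric, and K.~Irie \cite{Ir} showed that the closed geodesics of a generic surface are dense in the surface itself.

For billiards, variational methods give infinitely many periodic orbits (G.~Birkhoff \cite{Bi} in the plane, M.~Farber and S.~Tabachnikov \cite{FT} in higher dimension), but do not place them in a prescribed open set. Generic properties have been studied by V.~Petkov and L.~Stoyanov \cite{PS}, who showed that periodic orbits are generically nondegenerate. There are a Kupka--Smale theorem for ovals \cite{DOP}, a Franks lemma due to D.~Visscher \cite{Vi}, and results on homoclinic points and chaotic sets \cite{XZ,BFLS}. In any dimension, M.~Bessa, G.~Del Magno, J.~Lopes Dias, J.~P.~Gaiv\~ao and M.~J.~Torres \cite{BDLGT} proved that positive topological entropy is $C^2$-generic. These are the closest results we know of. To our knowledge the question was open in every dimension, including the plane.
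\bigskip

In this paper we answer it positively. A \emph{table} is a convex body of $\R^d$, $d\ge2$, whose boundary is $C^2$ with positive definite second fundamental form. Its phase space is the set of oriented lines that meet its interior. The results and the method can be summed up in three points.

\bigskip\noindent\textsf{1) Every trajectory can be closed.}

\begin{theorem}
Let $K$ be a table and $\ell$ a line meeting its interior. There are tables arbitrarily $C^2$-close to $K$ for which $\ell$ is periodic.
\end{theorem}

\noindent\textsf{2) The Liouville measure of a generic table can be recovered from its periodic orbits.}

\begin{theorem}
For a $C^2$-generic table of $\R^d$, the Liouville measure is a weak limit of convex combinations of uniform measures on nondegenerate periodic orbits. In particular these orbits are dense in the phase space.
\end{theorem}

We make no claim about the $C^r$ topologies with $r>2$.

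\bigskip\noindent\textsf{3) Cycles of a discretization become true orbits, provided the table has been prepared at the scale of the grid.}
\bigskip

The outline of our proof parallels P.-A.~Guih\'eneuf's study of discretizations of generic homeomorphisms \cite{Gu}. There, preservation of the measure provides cycles on a fine grid, through Lax's theorem \cite{La} and its variations. A finite extension proposition realizes the cycles by a nearby homeomorphism. They are then made persistent, and Baire's theorem concludes.

For billiards, the extension step only works if the error in the law of reflection is much smaller than the distance between impacts. The cycles of a discretization are far from satisfying this. We therefore deform the table at random \emph{before} looking for cycles, which has two effects.

First, $N$ consecutive impacts are typically at least $\exp(-C\log^2N)$ apart. We prove this by induction on the length of the orbit, in the spirit of V.~Kaloshin and B.~Hunt \cite{KH}.

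Second, the Hessian of the length along $m$ impacts becomes a random band matrix. Its inverse decays exponentially away from the diagonal, by an argument of J.~Schenker \cite{Sc}. As in A.~Katok's closing lemma \cite{Ka}, two pieces of orbit that visit the same cell can then be glued. We control only $O(m)$ impacts around the junction, so an error $e^{-cm}$ remains. The number of cells, and hence the length $N$ of the cycles, is $\exp(O(\log^2m))$. So the impacts are at least $\exp(-C\log^4m)$ apart, which is much more than the error.
\bigskip

Section \ref{frame} sets up the framework. In section \ref{dense} we reduce the two theorems to a variation of Lax's theorem. The two effects of a random deformation are established in sections \ref{sep} and \ref{loc}, and the variation is proved in section \ref{lax}.

\section{Framework}\label{frame}

\subsection*{The billiard map and the measure $\lambda$}
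We fix $d\ge2$ and set $k=d-1$. The oriented lines of $\R^d$ form a manifold $\Lin$ of dimension $2k$. We give it a Riemannian distance and the smooth measure $\lambda$ invariant under isometries. For a table $K$, let $\Lin_K$ be the set of lines meeting its interior. The billiard map $f_K:\Lin_K\to\Lin_K$ reflects a line at its exit point, and preserves $\lambda$. The \emph{Liouville measure} $\mu_K$ is the normalized restriction of $\lambda$ to $\Lin_K$; it depends continuously on $K$. For a closed polygon $\gamma$, we denote by $\mu_\gamma$ the uniform probability measure on the lines carrying its sides.

\subsection*{Generic properties}
The space $\Tab$ of tables has the $C^2$ topology. Radial functions identify it locally with an open subset of $C^2(\mathbf S^{k})$, so it is a Baire space. A property is \emph{generic} if it holds on a dense $G_\delta$ subset of $\Tab$.

\subsection*{Deformations of a table}
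Let $K_0$ be a table with $C^\infty$ boundary $\Gamma$ and outer unit normal $\nu$. For $u\in C^\infty(\Gamma)$ set $X_u(q)=q+u(q)\nu(q)$. Fix $\eps_0>0$ small enough that, for $\|u\|_{C^2}\le\eps_0$, the map $X_u$ parametrizes the boundary of a table $K_u$ whose principal curvatures lie between two fixed positive constants. All our functions $u$ satisfy this bound. The letters $c,C$ denote positive constants that may change from line to line; they depend on $K_0$ but not on $u$.

An orbit of $K_u$ is described by its \emph{sites} $q_i\in\Gamma$ and its impacts $x_i=X_u(q_i)$. The line from $x_i$ to $x_{i+1}$ is $\ell_i$, its direction is $v_i$, and its \emph{chord} is $|x_{i+1}-x_i|$. The law of reflection says that $v_{i-1}-v_i$ is a positive multiple of the outer normal at $x_i$. We will use three elementary facts.

\begin{enumerate}[(F1)]
\item The angle between a line and the boundary, at either end, is comparable to its chord. So two consecutive chords are comparable to each other and to $|v_{i-1}-v_i|$.
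\item In terms of the two end sites of a line, the density of $\lambda$ is comparable to $(\text{chord})^{2-k}$. So the lines with chord less than $\theta$ have measure at most $C\theta^2$.
\item If $\ell$ has chord at least $\theta$ in $K_u$ and $\ell'$ meets $K_{u'}$, then their entry points, and their exit points, are at distance at most $C\theta^{-2}\big(\dist(\ell,\ell')+\|u-u'\|_{C^0}\big)$.
\end{enumerate}

The first follows from the bounds on the curvature. The second follows from the formula $d\lambda=\sin\phi\,\sin\phi'\,|x-x'|^{-k}\,dx\,dx'$, where $\phi,\phi'$ are the angles with the boundary. The third follows from convexity, since $K_u$ contains a ball of radius $c\theta^2$ centred on $\ell$.

\subsection*{The length functional}
Choose a chart $y_i$ near each site and let $\Act=\sum_i|x_{i+1}-x_i|$. The law of reflection holds at $x_i$ if and only if $\partial\Act/\partial y_i=0$. The Hessian $H$ of $\Act$ is block tridiagonal. We denote its $k\times k$ blocks by $A_i=H(i,i)$ and $B_i=H(i,i+1)$. They are smooth functions of the neighbouring sites and of the $1$-jets of $u$ there, apart from one term of $A_i$, namely
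\begin{equation}\label{curv}
\alpha_i\,D^2u(y_i),\qquad\text{where }\alpha_i=\langle v_{i-1}-v_i,\nu(q_i)\rangle .
\end{equation}
Along an orbit, $\alpha_i$ is positive and comparable to the chord. If the chords are at least $\theta$, these smooth functions and their first derivatives are bounded by $C\theta^{-2}$.

A periodic orbit is \emph{nondegenerate} if it is a nondegenerate critical point of the length of closed polygons. By the implicit function theorem, it then persists for all nearby tables.

\subsection*{Grids}
For small $r>0$, the \emph{grid} $E_r$ is a maximal $r$-separated subset of $\Gamma$, and $P_r:\Gamma\to E_r$ is a measurable projection to a nearest point. Grids of different scales are treated as disjoint sets. Fix a smooth function $\chi$ on $\R^k$, equal to $1$ on the ball of radius $3$ and supported in the ball of radius $4$. For $z\in E_r$, let $y_z$ be normal coordinates centred at $z$, and let $\chi_z=\chi(y_z/r)$. For given $r$, the supports of the $\chi_z$ have bounded overlap.

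\section{Dense types of polygons}\label{dense}

We first describe the finite objects that can be turned into periodic orbits.

\begin{definition}
A \emph{polygon} of $K_u$ is a cyclic sequence of sites in which consecutive sites are distinct. Its \emph{defect} at the vertex $x_i$ is the distance between the outer unit normal at $x_i$ and $(v_{i-1}-v_i)/|v_{i-1}-v_i|$.

The polygon is \emph{$\eps$-closable} if there is $\delta\in(0,\eps)$ with the following property: at each vertex with nonzero defect, the defect is at most $\eps\delta$, and the site is at distance at least $\delta$ from the sites of all other vertices.
\end{definition}

The next statement plays the part of Lax's theorem. Its proof occupies sections \ref{sep} to \ref{lax}.

\begin{theoreme}[Billiard variation of Lax's theorem]\label{main}
Let $K_0$ be a smooth table, $\varphi\in C_c(\Lin)$ and $\eps>0$. There are $u\in C^\infty(\Gamma)$ with $\|u\|_{C^2}<\eps$ and an $\eps$-closable polygon $\gamma$ of $K_u$ such that
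\[\int\varphi\,d\mu_\gamma>\int\varphi\,d\mu_{K_0}-\eps .\]
\end{theoreme}

\begin{prop}[Finite extension]\label{ext}
Let $\|u\|_{C^2}\le\eps_0/2$ and let $\eps$ be small. For every $\eps$-closable polygon $\gamma$ of $K_u$, there is $u'$ with $\|u'-u\|_{C^2}\le C\eps$ such that $\gamma$ is a nondegenerate periodic orbit of $K_{u'}$.
\end{prop}

\begin{proof}[Proof of proposition \ref{ext}]
At each site with nonzero defect, take normal coordinates $y$ centred at the site and add $\chi(10y/\delta)\,t\cdot y$ to $u$. This moves no vertex and changes no other normal. The normal at the site is a local diffeomorphism of $t\in\R^k$, with uniform bounds, so some $t$ with $|t|\le C\eps\delta$ cancels the defect. The added terms have disjoint supports and $C^2$ norm at most $C\eps$.

Now add $s\psi$, where $\psi$ has zero $1$-jet and positive definite Hessian at every site. By \eqref{curv}, this adds $s$ times a positive definite matrix to the Hessian of the length. The sum is invertible for all small $s\ne0$.
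\end{proof}

\begin{theoreme}\label{generic}
For a generic $K\in\Tab$, the measure $\mu_K$ belongs to the weakly closed convex hull of the measures $\mu_\gamma$, where $\gamma$ runs over the nondegenerate periodic orbits. In particular these orbits are dense in $\Lin_K$.
\end{theoreme}

\begin{proof}[Proof of theorem \ref{generic}]
Let $\mathcal O(\varphi,\eps)$ be the set of tables $K$ having a nondegenerate periodic orbit $\gamma$ with $\int\varphi\,d\mu_\gamma>\int\varphi\,d\mu_K-\eps$. It is open by persistence. It is dense by theorem \ref{main} and proposition \ref{ext}, because smooth tables are dense and $\mu_K$ depends continuously on $K$.

Let $K$ lie in all the sets $\mathcal O(\varphi,1/n)$, with $\varphi$ in a countable uniformly dense subset of $C_c(\Lin)$. Then $\sup_\gamma\int\varphi\,d\mu_\gamma\ge\int\varphi\,d\mu_K$ for every continuous $\varphi$ on the compact set $\overline{\Lin_K}$. The Hahn--Banach theorem gives the first assertion. The second holds because $\mu_K$ has full support.
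\end{proof}

\begin{coro}[Closing lemma]\label{closing}
For all $K\in\Tab$ and $\ell\in\Lin_K$, there are tables arbitrarily close to $K$ for which $\ell$ is periodic.
\end{coro}

\begin{proof}[Proof of corollary \ref{closing}]
Take a generic $K'$ close to $K$. It has periodic lines arbitrarily close to $\ell$. Apply to $K'$ an isometry close to the identity that sends one of them to $\ell$.
\end{proof}

\section{Separation of the impacts}\label{sep}

We now define the random deformations. The constant $L$ below depends only on $K_0$ and is fixed in the proof of proposition \ref{separ}.

\begin{definition}
For a large integer $N$, set $J=21+4\lceil3\log N\rceil$, $r_j=N^{-Lj}$ and $\rho(N)=r_J$. The \emph{random deformation of order $N$} is
\[\sum_{j=1}^J\ \sum_{z\in E_{r_j}}\chi_z\,(s_z+t_z\cdot y_z).\]
Its parameters are independent. For $z\in E_{r_j}$, the height $s_z$ is uniform in $[-r_j^2/N,r_j^2/N]$ and the slope $t_z$ is uniform in $[-r_j/N,r_j/N]^k$.
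\end{definition}

This function has $C^2$ norm at most $C(\log N)/N$ and $C^3$ norm at most $C/\rho(N)$. Once $L$ is fixed,
\begin{equation}\label{rho}
\exp(-C\log^2N)\le\rho(N)\le\exp(-\log^2N).
\end{equation}

Suppose that $u$ depends on parameters $\omega$ that are uniform in a box. We choose the table and the orbit together: $\Prob$ is the probability proportional to $d\omega\,d\lambda(\ell_0)$ on the set $\{\ell_0\in\Lin_{K_u}\}$. It is invariant under the shift of time and under time reversal. Conditioning on some of the parameters gives a probability of the same form.

\begin{prop}\label{separ}
Let $u$ be the sum of a fixed function of $C^2$ norm at most $\eps_0/2$ and of the random deformation of order $N$. For $N$ large, independently of the fixed function, the sites $q_0,\dots,q_N$ are pairwise at distance at least $10\rho(N)$ with probability at least $1-N^{-10}$.
\end{prop}

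A \emph{window} is an interval of integers of length at most $2N$. It is \emph{steep} if the chords between its sites are at least $N^{-10}$. The following lemma says that one isolated site randomizes the next site, and that two consecutive isolated sites randomize any later line.

\begin{lemme}\label{kick}
There is $C$, independent of $L$, such that the following holds if $L$ and $N$ are large. Let $r$ be one of the $r_j$, let $[a,b]$ be a window, and let $\delta>0$.
\begin{enumerate}[(i)]
\item Let $b=i+1$. Consider the event: the window is steep, $q_i$ is at distance at least $10r$ from $q_a,\dots,q_{i-1}$, and $q_{i+1}$ is within $\delta$ of one of these sites. Its probability is at most $N^C(\delta/r)^k$.
\item Let $a<i\le b-3$. Consider the event: the window is steep, $q_i$ and $q_{i+1}$ are at distance at least $10r$ from all other sites of the window, and each of $q_{b-1},q_b$ is within $\delta$ of one of $q_a,\dots,q_{i-1}$. Its probability is at most $N^C(\delta/r)^{2k}$.
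\end{enumerate}
\end{lemme}

\begin{proof}[Proof of lemma \ref{kick}]
We prove (ii). By invariance we can take $\ell_{i-1}$ as the initial line. Let $z=P_r(q_i)$ and $z'=P_r(q_{i+1})$. Deleting all terms of scale $r$ changes $u$ by at most $Cr$ in $C^1$ norm. By (F1) and (F3), this moves $q_i$ and $q_{i+1}$ by at most $N^Cr$. So, once $\ell_{i-1}$ and the parameters of the other scales are fixed, there are at most $N^C$ possibilities for $(z,z')$.

Fix one of them, and fix all parameters except $t=(t_z,t_{z'})$. Let $T$ be the set of $t$ for which the event occurs with this pair $(z,z')$. Let $u^0$ be the function corresponding to $t=0$.

For $t\in T$, the other sites of the window lie outside the supports of $\chi_z$ and $\chi_{z'}$. Both $K_u$ and $K_{u^0}$ are convex, so the reflections at these sites are also reflections in $K_{u^0}$. Hence $q_a,\dots,q_{i-1}$ do not depend on $t\in T$, and
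\[\ell_{b-1}=f_{K_{u^0}}^{\,b-i-2}(\ell_{i+1}).\]
By (F2), the line $\ell_{b-1}$ lies in a fixed set of measure at most $N^C\delta^{2k}$. Since $f_{K_{u^0}}$ preserves $\lambda$, so does the line $\ell_{i+1}$.

We claim that on $T$, the parameter $t$ is an $N^C$-Lipschitz function of $\ell_{i+1}$. Take $t,\tilde t\in T$, and let $\Delta$ be the distance between the corresponding lines $\ell_{i+1}$. By (F3), the corresponding impacts $x_i$, and the impacts $x_{i+1}$, differ by at most
\[N^C\big(\Delta+r|t-\tilde t|\big).\]
A bound of the same form then holds for the direction $v_i$ and, by (F1), for the normals at these two impacts. An impact and its normal determine $Du$ at the site in a Lipschitz way. Moreover $t_z=Du-Du^0$ at $q_i$, and $t_{z'}=Du-Du^0$ at $q_{i+1}$, and $Du^0$ is Lipschitz. Therefore $|t-\tilde t|\le N^C(\Delta+r|t-\tilde t|)$. For $L$ large we have $N^Cr\le1/2$, and the claim follows.

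So $T$ has volume at most $N^C\delta^{2k}$, while $t$ is uniform in a box of volume $(2r/N)^{2k}$. This proves (ii).

For (i), only $t=t_z$ varies. The site $q_{i+1}$ lies in a fixed subset of $\Gamma$ of volume at most $CN\delta^k$. It is outside the support of $\chi_z$, because the window is steep. The same estimate shows that $t$ is an $N^C$-Lipschitz function of $q_{i+1}$.
\end{proof}

\begin{proof}[Proof of proposition \ref{separ}]
Fix $L$ so that both bounds of lemma \ref{kick} are less than $N^{-18}$ when $\delta/r=10N^{-L}$. By (F2), a given window fails to be steep with probability less than $N^{-18}$.

In a window, call a site \emph{$j$-new} if it is at distance at least $10r_j$ from all earlier sites of the window. By part (i) of the lemma:
\begin{itemize}
\item[$(*)$] the probability that the window is steep, that $q_i$ is $j$-new, and that $q_{i+1}$ is not $(j+1)$-new, is at most $N^{-18}$.
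\end{itemize}
Let $p(n,j)$ be the probability that $q_0$ is not $j$-new in $[-n,0]$. The first site of a window is $1$-new, so $(*)$ gives $p(20,21)\le21N^{-18}$. We claim that for $20\le n\le N$ and $j+4\le J$,
\begin{equation}\label{rec}
p\big(\lfloor3n/2\rfloor,j+4\big)\le6\,p(n,j)+5N^{-18}.
\end{equation}

Work in the window $[-\lfloor3n/2\rfloor,0]$ and let $i=-\lceil3n/4\rceil$. Every time of the window is within $n$ of both $i$ and $i+1$. By invariance and time reversal, the following hold outside an event of probability $6p(n,j)+N^{-18}$:
\begin{itemize}
\item the window is steep;
\item $q_i$ and $q_{i+1}$ are at distance at least $10r_j$ from all other sites of the window;
\item each of $q_{-3},q_{-2}$ is at distance at least $10r_j$ from its $n$ predecessors.
\end{itemize}
If neither $q_{-3}$ nor $q_{-2}$ is $(j+1)$-new, then each of them is within $10r_{j+1}$ of a site earlier than $q_i$. By part (ii) of the lemma with $b=-2$, this has probability at most $N^{-18}$. Otherwise, three applications of $(*)$ show that, outside an event of probability $3N^{-18}$, the site $q_{-2}$ is $(j+2)$-new, $q_{-1}$ is $(j+3)$-new and $q_0$ is $(j+4)$-new. This proves \eqref{rec}.

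Starting from $n=20$, at most $\lceil3\log N\rceil$ applications of \eqref{rec} lead to $n\ge N$. Hence $p(N,J)\le C\,6^{3\log N}N^{-18}\le N^{-12}$. It remains to sum over the $N+1$ sites.
\end{proof}

\section{Localization of the second variation}\label{loc}

We now fix the random table used in the rest of the paper. Let $\eta,\theta_0>0$ be small constants, on which $c$ and $C$ may depend from now on. Let $m$ be an integer tending to infinity, and set
\[M=5m,\qquad\rho=\rho(m^2),\qquad N=\lceil\rho^{-16k^2}\rceil,\qquad\delta=\rho(N).\]
By \eqref{rho}, $m^C\rho\to0$ for every $C$, and
\begin{equation}\label{delta}
\delta\ge\exp(-C\log^4m).
\end{equation}

We take $u=u_1+u_2+u_3$, with independent parameters. Here $u_1$ and $u_3$ are the random deformations of orders $m^2$ and $N$, and
\[u_2=\frac12\sum_{\zeta\in E_{\rho^2}}\chi_\zeta\,\big\langle W_\zeta(y_z-y_z(\zeta)),\,y_z-y_z(\zeta)\big\rangle,\qquad z=P_\rho(\zeta).\]
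Each $W_\zeta$ is uniform in the cube $\mathcal W$ of symmetric $k\times k$ matrices with entries in $[-\eta,\eta]$. For $m$ large,
\begin{equation}\label{norms}
\|u\|_{C^2}\le C_0\eta,\qquad\|u_1+u_2\|_{C^3}\le C\rho^{-2},\qquad\|u_3\|_{C^2}\le\rho,
\end{equation}
where $C_0$ depends only on $K_0$. By conditioning, proposition \ref{separ} applies at both orders $m^2$ and $N$.

For a site $q_i$, set $\zeta_i=P_{\rho^2}(q_i)$ and $z_i=P_\rho(\zeta_i)$. We write the Hessian $H$ of the length in the charts $y_{z_i}$, and denote by $H_I$ its restriction to an interval $I$ of times. A time $l$ is \emph{regular} if $\ell_l$ has chord at least $\theta_0$. For $i\le j$, let $w(i,j)=w(j,i)$ be the number of regular times in $(i,j]$.

\begin{definition}\label{good}
Given constants $c_1,C_1>0$, time $0$ is \emph{good} if:
\begin{enumerate}[(a)]
\item the sites $q_i$, $|i|\le M+1$, are pairwise at distance at least $10\rho$, and the chords between them are at least $m^{-2}$;
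\item $w(-m,0)\ge m/2$ and $w(0,m)\ge m/2$;
\item for each of the intervals $I=[-M,-1]$, $[1,M]$, $[-M,M]$ and all $i,j\in I$,
\begin{equation}\label{decay}
\|H_I^{-1}(i,j)\|\le m^{C_1}e^{-c_1w(i,j)}.
\end{equation}
\end{enumerate}
Goodness of other times is defined by shifting.
\end{definition}

\begin{prop}\label{mostgood}
For suitable $c_1,C_1$, time $0$ is good with probability at least $1-C_2\theta_0^2-o(1)$, where $C_2$ depends only on $K_0$.
\end{prop}

We need two lemmas. The first says that the curvatures met by an orbit remain random once the orbit is known.

\begin{lemme}\label{indep}
There are a $\sigma$-algebra $\mathcal F$ and an event $G\in\mathcal F$ of probability $1-o(1)$ on which (a) holds and such that, conditionally on $\mathcal F$ and on $G$:
\begin{itemize}
\item the matrices $W_i=W_{\zeta_i}$, $|i|\le M$, are independent and uniform in $\mathcal W$;
\item the impacts $x_i$, $|i|\le M+1$, and the blocks $B_i$ and $A_i^0=A_i-\alpha_iW_i$ of $H_{[-M,M]}$ are fixed.
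\end{itemize}
\end{lemme}

\begin{proof}[Proof of lemma \ref{indep}]
Property (a) has probability $1-o(1)$ by proposition \ref{separ} and (F2). Split this event according to the sequence $(\zeta_i)_{|i|\le M}$, and take $\ell_{-M-1}$ as the initial line. The function $\chi_{z_i}$ equals $1$ near $q_i$ and vanishes near the other sites of (a). The same is true of $\chi_{\zeta_i}$.

We change variables. For $|i|\le M$, replace the parameters $(s_{z_i},t_{z_i})$ of $u_1$ by $(\sigma_i,g_i)$, where $\sigma_i$ is the abscissa of $x_i$ on $\ell_{i-1}$ and $g_i=Du(q_i)$. Together with the initial line, the new variables determine successively the impacts, the normals and the lines.

Near $q_i$, write $u=u^*+s+t\cdot y$ with $(s,t,y)=(s_{z_i},t_{z_i},y_{z_i})$. Let $y(\sigma)$ and $h(\sigma)$ be the coordinate and the height above $\Gamma$ of the point of $\ell_{i-1}$ with abscissa $\sigma$. The old variables are recovered by
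\[t=g-Du^*(y(\sigma)),\qquad s=h(\sigma)-u^*(y(\sigma))-t\cdot y(\sigma).\]
These formulas give $ds+y\cdot dt=(h'-g\cdot y')\,d\sigma$. The change of variables is triangular in $i$, so its Jacobian is
\[\prod_i\big|h'(\sigma_i)-g_i\cdot y'(\sigma_i)\big|.\]
It does not depend on the $W_i$. Hence, in the new variables, the density of $\Prob$ depends on the $W_i$ only through the requirement that each $(s_{z_i},t_{z_i})$ lie in its box.

Let $\mathcal F$ be generated by the event (a), the sequence $(\zeta_i)$, and all the new variables except the $W_i$. Let $G$ be the part of (a) where the requirement holds for every choice of the $W_i$ in $\mathcal W$. The two assertions hold on $G$, by \eqref{curv}.

Changing $W_i$ moves $t_{z_i}$ by at most $C\rho^2$ and $s_{z_i}$ by at most $C\rho^3$. So if (a) holds but $G$ does not, some $(s_{z_i},t_{z_i})$ lies in a layer along the boundary of its box, of relative volume at most $Cm^2\rho$. As in lemma \ref{kick}, once $\ell_{i-1}$ and the parameters of the other scales are fixed, there are at most $m^C$ possibilities for $z_i$. So this event has probability at most $m^C\rho=o(1)$.
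\end{proof}

The second lemma concerns random matrices only. We use Wegner's estimate (\cite{We}, see also \cite[chapter 4]{AW}) in the following form. \emph{Let $S$ be a random real symmetric $n\times n$ matrix. If, given the off-diagonal entries, the diagonal entries are independent with densities at most $\beta$, then $\Prob(\|S^{-1}\|\ge t)\le Cn\beta/t$ for all $t>0$.} The idea of rescaling the Schur complements one at a time is Schenker's \cite{Sc}.

\begin{lemme}\label{green}
Let $H_I$ be a symmetric block tridiagonal matrix on an interval $I$ of at most $2M+1$ times. Suppose that its blocks $B_i$ are fixed and that $A_i=A_i^0+\alpha_iW_i$, where $A_i^0$ and $\alpha_i>0$ are fixed and the $W_i$ are independent and uniform in $\mathcal W$. Suppose that the numbers $\|A_i^0\|$, $\|B_i\|$, $\alpha_i^{\pm1}$ are at most $m^C$, and at most $C$ when $i$ is within $2$ of a regular time. Then, for suitable $c_1,C_1$, with probability at least $1-1/m$ the bound \eqref{decay} holds for all $i,j\in I$.
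\end{lemme}

\begin{proof}[Proof of lemma \ref{green}]
Let $a=\min I$. Define $S_a=A_a$ and $S_l=A_l-B_{l-1}^TS_{l-1}^{-1}B_{l-1}$, and for $i\le j$ set
\[\Pi_{i,j}=S_i^{-1}B_iS_{i+1}^{-1}\cdots B_{j-1}S_j^{-1}.\]
Gaussian elimination gives
\begin{equation}\label{gauss}
\Pi_{i,j}=\pm H_{[a,j]}^{-1}(i,j),\qquad H_I^{-1}(i,j+1)=\pm\Pi_{i,j}B_j\,H_I^{-1}(j+1,j+1).
\end{equation}
By Wegner's estimate and the first identity, $\E\|\Pi_{i,j}\|^{1/2}\le m^C$. We will show that
\begin{equation}\label{moment}
\E\|\Pi_{i,j}\|^{1/4}\le m^Ce^{-cw(i,j)}.
\end{equation}
The lemma then follows from Markov's inequality summed over all pairs $(i,j)$, the second identity of \eqref{gauss}, and Wegner's estimate for $H_I$.

Choose a set $\Lambda$ of regular times strictly between $i$ and $j$, pairwise at distance at least $3$, with $|\Lambda|\ge w(i,j)/3-1$. The map $(A_l)\mapsto(S_l)$ has Jacobian $1$. So the density of $(S_l)$ is proportional to the indicator of the conditions
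\[S_l+B_{l-1}^TS_{l-1}^{-1}B_{l-1}\in A_l^0+\alpha_l\mathcal W,\]
where the second term is omitted for $l=a$. Each condition involves at most two consecutive matrices.

For $l\in\Lambda$ let $R_l=\|S_l\|$. Let $\mathcal G$ be generated by the $S_l$, $l\notin\Lambda$, and the $S_l/R_l$, $l\in\Lambda$. Given $\mathcal G$, the $R_l$ are independent. The density of $R_l$ is proportional to $R^{D-1}$ on some set $\Sigma_l\subset(0,\infty)$, where $D=k(k+1)/2$. Moreover $\|\Pi_{i,j}\|$ is the product of a $\mathcal G$-measurable factor and of $\prod_{l\in\Lambda}R_l^{-1}$. Setting
\[\kappa_l=\frac{\E(R_l^{-1/4}\mid\mathcal G)}{\E(R_l^{-1/2}\mid\mathcal G)^{1/2}}\le1,\]
we obtain, by the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
\E\|\Pi_{i,j}\|^{1/4}=\E\Big[\E\big(\|\Pi_{i,j}\|^{1/2}\mid\mathcal G\big)^{1/2}\prod_{l\in\Lambda}\kappa_l\Big]\le m^C\Big(\E\prod_{l\in\Lambda}\kappa_l^2\Big)^{1/2}.
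\end{equation}

Let $G_l$ be the event that $\|S_{l-1}^{-1}\|\le C_3$, $\|S_l^{-1}\|\le C_3$ and $W_l,W_{l+1}\in\frac12\mathcal W$. It depends only on the $W_n$ with $n\le l+1$. Given the $W_n$ with $n\le l-2$, Wegner's estimate shows that its probability is at least $4^{-D}-C/C_3$. We fix $C_3$ so that this is at least $4^{-D}/2$.

On $G_l$ we have $R_l\ge c$ and $\Sigma_l\subset(0,C]$. Multiplying $S_l$ by a factor in $[1,1+c]$ changes only $A_l$ and $A_{l+1}$, and for $c$ small it keeps $W_l$ and $W_{l+1}$ in $\mathcal W$. So $\Sigma_l$ contains $[R_l,(1+c)R_l]$. Hence the conditional variance of $R_l^{-1/4}$ is at least $c$, while $\E(R_l^{-1/2}\mid\mathcal G)\le C$. Therefore $\kappa_l^2\le1-c\,\mathbf 1_{G_l}$.

Conditioning successively along $\Lambda$ gives $\E\prod\kappa_l^2\le e^{-c|\Lambda|}$. With \eqref{cs}, this proves \eqref{moment}.
\end{proof}

\begin{proof}[Proof of proposition \ref{mostgood}]
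By (F2) and Markov's inequality, (b) fails with probability at most $C_2\theta_0^2$. On the event $G$ of lemma \ref{indep}, property (a) holds. By (F1), the hypotheses of lemma \ref{green} hold there conditionally on $\mathcal F$. This gives (c) with conditional probability at least $1-3/m$.
\end{proof}

\section{Cycles of the discretization}\label{lax}

We discretize the good times. The cell of a good time records the position of the line and the effect of the past on the second variation. The latter is measured, at time $0$, by
\[\Omega=B_{-1}^T\,H_{[-M,-1]}^{-1}(-1,-1)\,B_{-1}.\]

\begin{definition}
If time $0$ is good, its \emph{cell} consists of $z_0$, $P_{\rho^4}(q_{-1})$, $P_{\rho^4}(q_0)$, and the integer parts of the entries of $\rho^{-4}\Omega$. The cells of other good times are defined by shifting.
\end{definition}

Since $\|\Omega\|\le m^C$, there are at most $\rho^{-15k^2}$ cells for $m$ large. Every sufficiently long return to a cell gives a closable polygon.

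\begin{prop}\label{glue}
Let $\eps>0$ and let $m$ be large. Suppose that $\tau$ and $\tau'\ge\tau+3M$ are good times with the same cell, and that $q_\tau,\dots,q_{\tau'}$ are pairwise at distance at least $10\delta$. Then $K_u$ has an $\eps$-closable polygon with $\tau'-\tau$ sides, whose lines are respectively within $m^C\rho^3$ of $\ell_\tau,\dots,\ell_{\tau'-1}$.
\end{prop}

\begin{proof}[Proof of proposition \ref{glue}]
Consider the polygon $(q_\tau,\dots,q_{\tau'-1})$. Number its sites around the junction by
\[p_i=q_{\tau'+i}\quad(-M-1\le i<0),\qquad p_i=q_{\tau+i}\quad(0\le i\le M+1),\]
each with its own chart. The charts at times $\tau$ and $\tau'$ coincide, since the cells do. Freeze $p_{\pm(M+1)}$ and regard $\Act$ as a function of the sites of index $|i|\le M$. Its gradient at $p$ vanishes except at $i=-1,0$, where it is at most $m^C\rho^4$. In this proof, $w$ counts the regular times around $\tau'$ for $l\le0$ and around $\tau$ for $l>0$.

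\medskip\noindent\emph{The linear problem.}
Let $H_-$ be the matrix $H_{[-M,-1]}$ of time $\tau'$, and $H_+$ the matrix $H_{[1,M]}$ of time $\tau$. Let $\widetilde H$ be the symmetric block tridiagonal matrix made of $H_-$, the block $B_{-1}$ of time $\tau'$, the blocks $A_0,B_0$ of time $\tau$, and $H_+$. Its Schur complement at $0$ is
\[S=A_0-\Omega(\tau')-B_0H_+^{-1}(1,1)B_0^T.\]
With $\Omega(\tau)$ in place of $\Omega(\tau')$, this would be the inverse of the block $H_{[-M,M]}^{-1}(0,0)$ of time $\tau$. The two differ by at most $C\rho^4$, so $\|S^{-1}\|\le m^C$.

Set $V_0=\mathrm{Id}$, $V_i=-H_+^{-1}(i,1)B_0^T$ for $i>0$, and $V_i=-H_-^{-1}(i,-1)B_{-1}$ for $i<0$. Then
\[\widetilde H^{-1}(i,j)=(H_-^{-1}\oplus0\oplus H_+^{-1})(i,j)+V_iS^{-1}V_j^T.\]
By \eqref{decay} and the triangle inequality for $w$,
\begin{equation}\label{tilde}
\|\widetilde H^{-1}(i,j)\|\le m^Ce^{-c_1w(i,j)}.
\end{equation}

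\medskip\noindent\emph{The nonlinear problem.}
Consider displacements $\xi=(\xi_i)_{|i|\le M}$ with $\max|\xi_i|\le\rho^3$. By \eqref{curv} and \eqref{norms}, the Hessian of $\Act$ at $p+\xi$ differs from $\widetilde H$ by a block tridiagonal matrix whose entries are at most $m^C\rho$. So the map
\[\xi\longmapsto\xi-\widetilde H^{-1}\nabla\Act(p+\xi)\]
is $m^C\rho$-Lipschitz on this ball. It moves the origin by at most $m^C\rho^4$. Hence it has a fixed point $\xi$, and $p+\xi$ satisfies the law of reflection at every index $|i|\le M$.

Integrating the Hessian from $p$ to $p+\xi$ gives $(\widetilde H+Q)\xi=-\nabla\Act(p)$, where $Q$ is block tridiagonal with entries at most $m^C\rho$. Use the norm $\max_ie^{c_1w(0,i)}|\xi_i|$. In this norm, $\|\widetilde H^{-1}\|\le m^C$ by \eqref{tilde}, $\|Q\|\le m^C\rho$, and $\|\nabla\Act(p)\|\le m^C\rho^4$. So $\xi$ has norm at most $1$. By property (b),
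\begin{equation}\label{small}
|\xi_i|\le e^{-c_1m/2}\qquad\text{for }|i|\ge m.
\end{equation}

\medskip\noindent\emph{Placing the defects.}
Call the sites $p_i$ with $|i|<m$ \emph{central}. We look for $b\in[m+1,M-1]$ such that $p_b$ and $p_{b+1}$ are at distance at least $2\rho$ from all central sites. By (a) at time $\tau$, the central sites with $i\ge0$ are no obstacle, and each of the others is within $2\rho$ of at most one of $p_m,\dots,p_M$. So at most $2m$ of the $4m-1$ values of $b$ are excluded, and a suitable $b$ exists. In the same way, using (a) at time $\tau'$, choose $a\in[-M+1,-m-1]$ such that $p_{a-1}$ and $p_a$ are at distance at least $2\rho$ from all central sites.

Let $\gamma$ be the polygon obtained by moving $p_i$ to $p_i+\xi_i$ for $a\le i\le b$ and leaving all other sites unchanged. Its defect vanishes except at the indices $a-1,a,b,b+1$. By \eqref{small}, it is at most $m^Ce^{-c_1m/2}$ there. By \eqref{delta}, this is less than $\eps\delta$ for $m$ large.

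The central sites have moved by at most $C\rho^3$, and the others by at most $Ce^{-c_1m/2}=o(\delta)$. So each of the four exceptional sites is at distance at least $\rho\ge\delta$ from the central sites, and at least $\delta$ from all the others. Thus $\gamma$ is $\eps$-closable.

Finally, every site has moved by at most $C\rho^3$, the site $q_\tau$ is within $C\rho^4$ of $q_{\tau'}$, and the chords concerned are at least $m^{-2}$. This gives the assertion on the lines.
\end{proof}

It remains to use the invariance of the measure to cover most of a long orbit by cycles of the discretization. In Lax's theorem the cycles come from the marriage lemma; here it is enough to erase loops.

\begin{proof}[Proof of theorem \ref{main}]
We may assume that $|\varphi|\le1$ and $\eps<\min(1,\eps_0/2)$. Set
\[\psi=\varphi-\int\varphi\,d\mu_{K_0}+\eps,\]
so that $|\psi|\le3$. Choose $\eta$ so small that $C_0\eta<\eps$ and that $\int\psi\,d\mu_{K_u}\ge9\eps/10$ whenever $\|u\|_{C^2}\le C_0\eta$. By proposition \ref{mostgood}, we can choose $\theta_0$ so that, for $m$ large, time $0$ is good with probability at least $1-\eps/10$.

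By invariance, the random variable
\[Y=\frac1N\sum_{i=0}^{N-1}\big(\psi(\ell_i)-3\cdot\mathbf 1_{\{i\text{ is not good}\}}\big)\]
has expectation at least $6\eps/10$, and $|Y|\le6$. By proposition \ref{separ}, there are therefore a function $u$ and an orbit of $K_u$ such that $Y\ge\eps/2$ and $q_0,\dots,q_N$ are pairwise at distance at least $10\delta$.

Let $\tau_1$ be the first good time in $[0,N-1]$, and $\tau_1'$ the last good time in $[0,N-1]$ with the same cell. Let $\tau_2$ be the first good time after $\tau_1'$, and continue in the same way. The intervals $[\tau_j,\tau_j']$ are disjoint and cover all good times. The cells of the $\tau_j$ are distinct, so there are at most $\rho^{-15k^2}\le\rho N$ intervals.

Discard the intervals with $\tau_j'-\tau_j<3M$, and the right endpoints of the others. This removes at most $3M\rho N=o(N)$ times. So the sum of $\psi(\ell_i)$ over the remaining intervals is at least $NY-o(N)\ge\eps N/3$. One of these intervals $[\tau,\tau'-1]$ thus satisfies
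\[\frac1{\tau'-\tau}\sum_{i=\tau}^{\tau'-1}\psi(\ell_i)\ge\frac\eps3 .\]
Proposition \ref{glue} gives an $\eps$-closable polygon $\gamma$ of $K_u$ whose lines are $o(1)$-close to these $\ell_i$. Since $\psi$ is uniformly continuous, $\int\psi\,d\mu_\gamma>0$ for $m$ large. This is the required inequality.
\end{proof}

\end{document}
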